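\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
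\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\name}[1]{\textsc{#1}}

\begin{document}

\title{Degree bounds for invariants: a matter of rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group of rank $r$. We show that the invariants of a representation whose weights have length at most $d$ are generated in degree at most $d^{5r+o(1)}$, whatever the dimension of the representation. Degrees of order $d^r$ are necessary. So the growth exponent of the degree bound is proportional to the rank of $G$, whereas the exponent in Derksen's bound is a multiple of $\dim G$.
\end{abstract}

\maketitle

\section*{Introduction}

For a representation $V$ of a reductive group $G$, let $\beta(G,V)$ be the least integer such that the ring of invariants $\OO(V)^G$ is generated in degrees $\le\beta(G,V)$. The classical way of asking for the size of this number is to fix the group and to let the representation grow, as for forms of large degree $d$ in a given number of variables.

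For binary forms \name{Jordan} \cite{Jo} found a bound of order $d^6$. For other groups the problem goes back to \name{Hilbert} \cite{Hi}, whose method was made explicit by \name{Popov} \cite{Po}. This history is told in \cite{DKr} and \cite{DKe}.

To state the problem precisely, let $G$ be connected of rank $r$, and say that $V$ has \emph{size} $\le d$ if all its weights have length $\le d$, for some fixed norm. Put
\[
\beta(G,d):=\sup\{\beta(G,V)\mid V \text{ has size}\le d\},\qquad
\omega(G):=\limsup_{d\to\infty}\frac{\log\beta(G,d)}{\log d}.
\]
For a torus $\omega(G)=r$, by the lemma of \name{Steinitz}; see \cite{PT}, and \cite{We} for other bounds for tori. The best published general bound known to us is due to \name{Derksen} \cite{De}:
\[
\beta(G,V)\le\max\{2,\tfrac38\,\sigma^2\dim V\},\qquad \sigma=O(d^{\dim G}),
\]
where $\sigma$ is the degree needed to define the null cone. By \name{Weyl}'s polarization theorem one may assume $\dim V=O(d^{\dim G})$, and so $\omega(G)\le3\dim G$. The known lower bounds, such as those of \name{Derksen} and \name{Makam} \cite{DM}, come from tori. This leaves open whether the exponent is governed by the dimension of $G$ or by its rank. We show that it is the rank.

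Let $\ell=\ell(G)$ be the largest length of a chain $0=\fs_0\subsetneq\fs_1\subsetneq\dots\subsetneq\fs_\ell$ of semisimple subalgebras of the Lie algebra of $G$.

\begin{maintheorem}
For every connected complex reductive group $G$ of rank $r$ we have
\[
r\ \le\ \omega(G)\ \le\ r+2\ell\ \le\ 5r .
\]
In particular, for $\eps>0$ there is a constant $C=C(G,\eps)$ such that $\beta(G,V)\le C\,d^{5r+\eps}$ for all $d\ge1$ and all representations $V$ of size $\le d$.
\end{maintheorem}

The same bound holds for covariants. For any system of forms of degree $\le d$ in $q$ variables we get the exponent $5(q-1)$, and already a single form requires $q-1$. \name{Derksen}'s bound gives $2q^2+q-3$ for a single form. We do not determine the exact value of $\omega(G)$, which we expect to be $r$, and our proof does not give the constant $C$.

The proof does not pass through the null cone. An indecomposable invariant of degree $n$ defines, by duality, a form of degree $n$, and we look at a point $a$ of the unit sphere where this form is largest. \name{Cauchy}'s inequalities at $a$ do not involve $\dim V$. They force the approximate stabilizers of $a$ in a maximal compact subgroup to shrink at a definite rate, down to the precision $1/n$. Outside of $\ell$ ranges of scales, this shrinking can use only $r$ dimensions of the group.

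\subsection*{Organization of the paper}
Section 1 sets up the duality and introduces the approximate stabilizers.

Sections 2 and 3 contain the proof of the upper bound. In Section 2 we establish the rate of decay (Theorem~\ref{decay}). In Section 3 we account for the part of the decay which is due to semisimple subgroups.

Section 4 gives the lower bound and the applications to covariants and to forms.

\section{Decomposable invariants and duality}

\subsection{Notation}
Let $K\subset G$ be a maximal compact subgroup, $\fk$ its Lie algebra and $dg$ its Haar measure of volume $1$. We fix an invariant Euclidean norm $|\cdot|$ on $\fk$. It defines the length of a weight, and a bi-invariant distance on $K$. Representations carry a $K$-invariant Hermitian product, linear in the first variable. Since every $X\in\fk$ is conjugate into a given Cartan subalgebra, in a representation of size $\le d$ the operator $X$ has norm at most $d|X|$.

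\subsection{The dual form}
Let $V$ have size $\le d$ and put $n:=\beta(G,V)$, assumed $\ge 2$. Write $\OO(V)=\Sym(W)$ with $W=V^*$. Let $I\subset\OO(V)^G$ be the homogeneous maximal ideal, so that $I^2$ consists of the \emph{decomposable} invariants. We pass from $I^2$ to its annihilator, and we turn a linear function into a polynomial by evaluating it on powers. This is a classical device; see \cite[Section~2]{KP} for its use in the theory of perpetuants.

By the choice of $n$ there is a nonzero linear function $\psi_0$ on $I_n$ vanishing on $(I^2)_n$. Let $R(f)=\int_K gf\,dg$ be the Reynolds operator and put
\[
\psi:=\psi_0\circ R\colon \Sym^n(W)\to\CC,\qquad p(x):=\psi(x^n)\quad(x\in W).
\]
Since the powers $x^n$ span $\Sym^n(W)$, the form $p$ is not zero. Choose a unit vector $a\in W$ at which $|p|$ attains its maximum on the unit sphere, and normalize $\psi$ by $p(a)=1$.

\begin{proposition}\label{dual}
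\begin{enumerate}
\item For $0<m<n$ we have $\int_K\psi\big((ga)^m a^{n-m}\big)\,dg=0$.
\item For $y\perp a$ and $1\le j\le n$ we have $|\psi(y^ja^{n-j})|\le(ej/n)^{j/2}\|y\|^j$.
\item We have $\langle Xa,a\rangle=0$ for all $X\in\fk$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The integral equals $\psi_0(R(a^m)R(a^{n-m}))$.

(2) Let $\|y\|=1$. The polynomial $p(a+zy)=\sum_j\binom nj\psi(y^ja^{n-j})z^j$ is bounded by $(1+|z|^2)^{n/2}$. \name{Cauchy}'s inequality on the circle $|z|^2=j/n$ gives $\binom nj|\psi(y^ja^{n-j})|\le(en/j)^{j/2}$. Now use $\binom nj\ge(n/j)^j$.

(3) The same bound, for $z\to0$, shows that $\psi(ya^{n-1})=0$ if $y\perp a$. Hence $\psi(xa^{n-1})=\langle x,a\rangle$ for all $x$. Differentiating $p(e^{tX}a)=1$ gives the claim.
\end{proof}

\subsection{Approximate stabilizers}
For $g\in K$, $X\in\fk$ and $s>0$ define
\[
\zeta(g):=1-\langle ga,a\rangle,\qquad Q(X):=\|Xa\|^2,\qquad
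B(s):=\{g\in K\mid |\zeta(g)|\le s\}.
\]

\begin{lemma}\label{zeta}
\begin{enumerate}
\item $\re\zeta(g)=\frac12\|ga-a\|^2$ and $\zeta(g^{-1})=\overline{\zeta(g)}$.
\item $\zeta(gh)=\zeta(g)+\zeta(h)-\langle ha-a,\,g^{-1}a-a\rangle$.
\item $|\zeta(gh)|^{1/2}\le|\zeta(g)|^{1/2}+|\zeta(h)|^{1/2}$. In particular, a product of $m$ elements of $B(s)$ lies in $B(m^2s)$.
\item For $X\in\fk$ we have $|\zeta(e^X)|\le\frac12Q(X)$ and
\[
|\zeta(e^X)-\tfrac12Q(X)|\le\tfrac16\,d|X|\,Q(X),\qquad
\|e^Xa-a-Xa\|\le\tfrac12\,d|X|\,Q(X)^{1/2}.
\]
\item $\langle Xa,Ya\rangle$ is real for $X,Y\in\fk$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow by expanding the products, and they imply (3) by \name{Cauchy--Schwarz}. For (4), write $a=\sum a_x$ with $Xa_x=ixa_x$. Then $|x|\le d|X|$, $\sum x^2\|a_x\|^2=Q(X)$, and $\sum x\|a_x\|^2=0$ by Proposition~\ref{dual}(3). It remains to apply \name{Taylor}'s formula to $e^{ix}$. Finally, $\langle Xa,Ya\rangle-\langle Ya,Xa\rangle=\langle[X,Y]a,a\rangle=0$.
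\end{proof}

We measure subsets of $K$ at the resolution $1/d$. For $S\subseteq K$, let $\NN(S)$ be the largest number of points of $S$ with mutual distances $\ge1/d$. Let $q_1\ge q_2\ge\dots\ge0$ be the eigenvalues of the quadratic form $Q$, and put
\[
E(s):=\prod_i\min\{d^{-1},(s/q_i)^{1/2}\}.
\]

\begin{lemma}\label{volume}
There is a constant $C$, depending only on $K$, such that for large $d$ and all $s>0$
\[
\vol B(s)\le C\,\NN(B(s))\,E(s)\quad\text{and}\quad \NN(B(s))\,E(s)\le C\vol B(4s).
\]
\end{lemma}

\begin{proof}
Let $\{g_i\}\subset B(s)$ realize $\NN(B(s))$. Every element of $B(s)$ has the form $g_ie^X$ with $|X|<1/d$. Then $e^X\in B(4s)$, so $Q(X)\le12s$ by Lemma~\ref{zeta}(4). This gives the first inequality. For the second, note that the sets $g_i\exp\{X\mid |X|<1/(2d),\ Q(X)\le s\}$ are disjoint and contained in $B(4s)$.
\end{proof}

\section{The decay of the approximate stabilizers}

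\subsection{An integral which almost vanishes}
The integral $\int_K\langle ga,a\rangle^m dg$ is the squared norm of the invariant part of $a^m$. \name{Franks} and \name{Walter} \cite{FW} evaluate it by \name{Laplace}'s method, for a fixed vector and $m\to\infty$. We need estimates which are uniform in $a$ and in the representation, and for this we average over $m$.

\begin{proposition}\label{integral}
Let $M>0$ be real and let $1\le J\le n$ be an integer. For $1\le t\le n$ we have
\[
\Big|\int_K(1+t\zeta)^{-M}dg\Big|\le
C\Big(\Big(\frac tn\Big)^{1/2}\int_K|1+t\zeta|^{-M}dg+t^{-M}+\Big(\frac tn\Big)^{J/2}\Big),
\]
where $C$ depends only on $M$ and $J$.
\end{proposition}

\begin{proof}
Write $ga=\varphi a+y$ with $\varphi=1-\zeta(g)$ and $y\perp a$. Then $|\varphi|^2+\|y\|^2=1$ and $\|y\|^2\le2|\zeta(g)|$. Setting $u_j(g):=\psi(y^ja^{n-j})$ we have $u_0=1$ and, for $m\le n$,
\begin{equation}\label{expand}
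\psi\big((ga)^ma^{n-m}\big)=\sum_{j=0}^m\binom mj\varphi^{m-j}u_j .
\end{equation}
Since $\binom mj|\varphi|^{2(m-j)}\|y\|^{2j}\le1$, Proposition~\ref{dual}(2) gives, for all $m$ and $1\le j\le n$,
\begin{equation}\label{terms}
\Big|\binom mj\varphi^{m-j}u_j\Big|\le\binom mj^{1/2}\Big(\frac{ej}n\Big)^{j/2}\le\Big(\frac{e^2m}n\Big)^{j/2}.
\end{equation}
Put $T_m:=\sum_{j<J}\binom mj\varphi^{m-j}u_j$. We claim that
\begin{equation}\label{Tm}
\int_KT_m\,dg=O\big((m/n)^{J/2}\big)\quad\text{for all }m\ge1 .
\end{equation}
If $4e^2m\le n$, the integral of \eqref{expand} is zero, and \eqref{terms} bounds the terms with $j\ge J$ by a geometric series. If $4e^2m>n$, the claim follows directly from \eqref{terms}.

Now take the positive weights $\pi_m:=\binom{M+m-1}m t^m(1+t)^{-M-m}$. The binomial series and its derivatives give, for $|z|\le1$,
\[
\sum_{m\ge j}\pi_m\binom mj z^{m-j}=\binom{M+j-1}j\frac{t^j}{(1+t(1-z))^{M+j}} .
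\]
Taking $z=1$ we find $\sum\pi_m=1$ and $\sum\pi_mm^J=O(t^J)$, hence $\sum\pi_mm^{J/2}=O(t^{J/2})$. As $\pi_0\le t^{-M}$, Formula~\eqref{Tm} shows that the function
\[
\sum_{m\ge0}\pi_mT_m=(1+t\zeta)^{-M}\sum_{j<J}\binom{M+j-1}j\frac{t^ju_j}{(1+t\zeta)^j}
\]
has integral $O(t^{-M}+(t/n)^{J/2})$. Since $\re\zeta\ge0$, we have $|1+t\zeta|^2\ge2t|\zeta|\ge t\|y\|^2$. Therefore $t^j|u_j|\,|1+t\zeta|^{-j}\le(ejt/n)^{j/2}$ for $j\ge1$, and the result follows.
\end{proof}

\subsection{Measures on a half plane}
The next lemma turns the vanishing of such integrals into a statement about mass. It rests on the positivity of the \name{Poisson} kernel, in the way that some of \name{Tur\'an}'s power sum inequalities rest on that of the \name{Fej\'er} kernel \cite[Chapter~5]{Mo}.

\begin{lemma}\label{halfplane}
Let $\mu$ be a positive measure on $\{\re z\ge0\}$ of total mass at most $A$. Let $L\ge2$ be an integer and $0<s_1<s_0$. Assume that
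\[
\Big|\int(1+tz)^{-L}d\mu(z)\Big|\le A\,\frac{s_1}{s_0}\quad\text{for }1/s_0\le t\le1/s_1 .
\]
Then $\mu\{|z|\le2s_1\}\le18LA\,s_1/s_0$.
\end{lemma}

\begin{proof}
Put $f(s):=\int(s+z)^{-1}d\mu(z)$. Then $|f^{(j)}(s_0)|\le j!\,A\,s_0^{-j-1}$, and by assumption $|f^{(L-1)}(s)|\le(L-1)!\,s^{-L}As_1/s_0$ on $[s_1,s_0]$. \name{Taylor}'s formula at $s_0$, with integral remainder, gives
\[
|f(s_1)|\le\frac{(L-1)A}{s_0}+(L-1)A\,\frac{s_1}{s_0}\int_{s_1}^{s_0}\frac{(s-s_1)^{L-2}}{s^L}\,ds\le\frac{2LA}{s_0}.
\]
On the other hand, $\re(s_1+z)^{-1}$ is positive on the half plane, and it is at least $1/(9s_1)$ when $|z|\le2s_1$.
\end{proof}

\subsection{Passing to the limit}\label{limit}
From here until the end of Section 3 we fix $\kappa>0$ and assume that, for infinitely many integers $d$, there is a representation of size $\le d$ with
\[
n=\beta(G,V)\ge d^{\kappa}.
\]
Our aim is to prove $\kappa\le r+2\ell$.

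All the objects of Section 1 now depend on $d$. We fix a non-principal ultrafilter on the set of these $d$. The symbol $\lim$ and the words \emph{almost all $d$} refer to it. For $\gamma\in\RR$ put
\[
B_\gamma:=B(d^{-\gamma}),\qquad \nu(\gamma):=\lim\log_d\NN(B_\gamma).
\]
The function $\nu$ is non-increasing and non-negative, and $\nu(\gamma)=\dim K$ for $\gamma<0$.

\begin{theorem}\label{decay}
The function $\nu(\gamma)+\gamma$ is non-increasing on the interval $(0,\kappa)$.
\end{theorem}

Applied to the distribution of $\zeta$, Lemma~\ref{halfplane} would only show that the \emph{volume} of $B(s)$ decays at least linearly in $s$. But the volume also decays in the directions in which $B(s)$ is thinner than $1/d$, and $\NN$ does not see these. So we first integrate them out.

\begin{proof}
Call the numbers $\lim\log_d(d^2/q_i)\in[0,\infty]$ \emph{critical}. They are finite in number and $\nu$ is non-increasing. So it suffices to prove the claim in a neighborhood of each non-critical $\gamma\in(0,\kappa)$. In the proof all statements are meant for almost all $d$, and the implied constants are independent of $d$.

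\smallskip
\emph{First step: the thin directions.}
Choose $c>0$ such that $[\gamma-3c,\gamma+3c]$ lies in $(0,\kappa)$ and contains no critical number. Then there is a $k\ge0$ with
\begin{equation}\label{gap}
q_i\ge d^{2-\gamma+3c}\ \text{ for }i\le k,\qquad q_i\le d^{2-\gamma-3c}\ \text{ for }i>k .
\end{equation}
Put $\eta:=c/(2k+4)$, fix $\gamma-\eta<\alpha<\alpha_0<\alpha_1<\gamma+\eta$, and set
\[
s:=d^{-\alpha},\quad s_0:=d^{-\alpha_0},\quad s_1:=d^{-\alpha_1},\quad
\Lambda:=s/s_1,\quad v:=\vol B(4s).
\]
Note that $\Lambda^{k+2}\le d^c$.

Let $Y_1,\dots,Y_k$ be orthogonal eigenvectors of $Q$ for $q_1,\dots,q_k$, normalized by $Q(Y_i)=1$. By Lemma~\ref{zeta}(5) the vectors $Y_ia$ are orthonormal, and they are orthogonal to $a$. Define $w\colon K\to\CC^k$ by $w_i(g):=\langle Y_ia,g^{-1}a\rangle$. \name{Bessel}'s inequality gives
\begin{equation}\label{bessel}
|w(g)|^2\le\|g^{-1}a-a\|^2=2\re\zeta(g).
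\end{equation}
Let $D:=\{y\in\RR^k\mid |y|^2\le s\}$; for $k=0$ this is a point of measure $1$. For $y\in D$ write $Y:=\sum y_iY_i$. Then $Q(Y)=|y|^2$, and $d|Y|\le d^{-c}$ by \eqref{gap}. For $g\in B(4s)$ and $y\in D$ we obtain
\begin{align}
\zeta(ge^Y)&=\zeta(g)+\tfrac12|y|^2-y\cdot w(g)+O(d^{-c}s),\label{zetaY}\\
w(ge^Y)&=w(g)-y+O(d^{-c}s^{1/2}),\label{wY}
\end{align}
where the dot denotes the standard bilinear form on $\CC^k$. Indeed, \eqref{zetaY} follows from parts (2) and (4) of Lemma~\ref{zeta}, and \eqref{wY} from part (4) and the identity
\[
e^{-Y}g^{-1}a=g^{-1}a+(e^{-Y}-1)a+(e^{-Y}-1)(g^{-1}a-a).
\]
Completing the square in \eqref{zetaY} leads to the function
\[
\zeta^*:=\zeta-\tfrac12\,w\cdot w .
\]
The essential point is that $\re\zeta^*\ge0$, by \eqref{bessel}.

\smallskip
\emph{Second step: a transversal.}
Fix a smooth function $\chi_0\ge0$ on $\RR^k$ with integral $1$, supported in $|x|\le3$ and positive on $|x|\le2$. Put
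\[
\chi(g):=s_1^{-k/2}\chi_0\big(s_1^{-1/2}\re w(g)\big)\ \text{ for }g\in B(s),\qquad \chi(g):=0\ \text{ otherwise},
\]
and $\theta(h):=\int_D\chi(he^{-Y})\,dy$. For every continuous $F$ on $K$ we then have
\begin{equation}\label{fubini}
\int_KF\theta\,dh=\int_K\chi(g)\int_DF(ge^Y)\,dy\,dg .
\end{equation}
Since $e^{\pm Y}\in B(s/2)$, the function $\theta$ vanishes outside of $B(4s)$. Formula~\eqref{wY} shows that $\theta\le1+O(d^{-c}\Lambda^{(k+1)/2})=O(1)$ everywhere. Moreover,
\begin{equation}\label{theta}
\theta(h)=1+O(d^{-c}\Lambda^{(k+1)/2})\quad\text{for }h\in B(s/16).
\end{equation}
In fact, for such $h$ all the elements $he^{-Y}$ lie in $B(s)$, because $\frac14+\frac1{\sqrt2}<1$. Also $|w(h)|^2\le s/8$, so $D$ contains the ball of radius $3s_1^{1/2}$ around $-\re w(h)$. Taking $F=1$ in \eqref{fubini} we get
\begin{equation}\label{mass}
\int_K\chi\,dg=O(s^{-k/2}v).
\end{equation}

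\smallskip
\emph{Third step: integration along the thin directions.}
Let $1/s_0\le t\le1/s_1$, so that $1\le t\le d^{-2c}n$ and $d^{\alpha_0-\alpha}\le ts\le\Lambda$. Put $F:=(1+t\zeta)^{-M}$, where $M=L+k/2$ and $L$ is a large integer. We have $|F|\le1$, and $|F|\le(ts/16)^{-M}$ outside of $B(s/16)$. The set $B(4s)$ contains the ball of radius $s^{1/2}/d$ around $1$, so $v$ is bounded below by a fixed power of $d$. Hence we can fix $L$ and $J$ so large that $(ts)^{-M}$, $t^{-M}$ and $(t/n)^{J/2}$ are all $O(d^{-c}v)$. Proposition~\ref{integral} now gives $\int F\,dg=O(d^{-c}v)$, and by \eqref{theta}
\begin{equation}\label{Ftheta}
\int_KF\theta\,dh=O(d^{-c}\Lambda^{(k+1)/2}v).
\end{equation}

Let $\chi(g)\neq0$ and write $w=w(g)$, so that $|\re w|\le3s_1^{1/2}$. For $y\in\RR^k$ put
\[
z(y):=1+t\big(\zeta(g)+\tfrac12|y|^2-y\cdot w\big)=1+t\zeta^*(g)+\tfrac t2(y-w)\cdot(y-w).
\]
By \eqref{bessel} we have $\re z(y)\ge1+\frac t2|y-\re w|^2$. The function $z^{-M}$ is Lipschitz on $\re z\ge1$, so \eqref{zetaY} gives $F(ge^Y)=z(y)^{-M}+O(d^{-c}\Lambda)$ on $D$. The integral of $|z(y)|^{-M}$ over $\RR^k\setminus D$ is $O(s^{k/2}(ts)^{-M})$. The integral of $z(y)^{-M}$ over $\RR^k$ becomes a Gaussian integral after substituting $z^{-M}=\Gamma(M)^{-1}\int_0^\infty u^{M-1}e^{-uz}du$. Altogether,
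\[
\int_DF(ge^Y)\,dy=\frac{\Gamma(L)}{\Gamma(M)}\Big(\frac{2\pi}t\Big)^{k/2}(1+t\zeta^*(g))^{-L}+O(d^{-c}\Lambda s^{k/2}).
\]
We insert this in \eqref{fubini} and use \eqref{mass}, \eqref{Ftheta} and $t\le\Lambda/s$. The result is
\begin{equation}\label{star}
\int_K\chi\,(1+t\zeta^*)^{-L}dg=O(d^{-c}\Lambda^{k+1}s^{-k/2}v)=O\Big(\frac{s_1}{s_0}\,s^{-k/2}v\Big).
\end{equation}

\smallskip
\emph{Last step.}
Let $\mu$ be the image of the measure $\chi\,dg$ under $\zeta^*$. By \eqref{mass} and \eqref{star}, Lemma~\ref{halfplane} applies with $A=O(s^{-k/2}v)$. On $B(s_1)$ we have $|w|^2\le2s_1$, hence $|\zeta^*|\le2s_1$, and $\chi$ is at least a positive constant times $s_1^{-k/2}$. Therefore
\[
s_1^{-k/2}\vol B(s_1)=O\Big(\frac{s_1}{s_0}\,s^{-k/2}\vol B(4s)\Big).
\]
By \eqref{gap}, the quotient $E(u)/u^{k/2}$ does not depend on $u\in[s_1/4,4s]$. So Lemma~\ref{volume} yields
\[
\NN(B(s_1/4))=O\Big(\frac{s_1}{s_0}\,\NN(B(4s))\Big).
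\]
It follows that $\nu(\gamma_2)\le\nu(\gamma_1)-(\alpha_1-\alpha_0)$ whenever $\gamma_1<\alpha$ and $\gamma_2>\alpha_1$. Given $\gamma_1<\gamma_2$ in $(\gamma-\eta,\gamma+\eta)$, we let $\alpha,\alpha_0$ tend to $\gamma_1$ and $\alpha_1$ to $\gamma_2$. This proves the theorem.
\end{proof}

Theorem~\ref{decay} already gives $\kappa\le\dim G$. To replace the dimension by the rank we use that the group is not commutative.

\section{From the dimension to the rank}

\subsection{Limit groups}
Let $\lim B_\gamma\subseteq K$ be the limit in the Hausdorff metric, and put
\[
H_\gamma:=\bigcap_{\gamma'<\gamma}\lim B_{\gamma'} .
\]
By Lemma~\ref{zeta}(1) and (3) this is a closed subgroup of $K$. It decreases with $\gamma$, and it equals $K$ for $\gamma\le0$. Let $\fh_\gamma$ be its Lie algebra and $\fs_\gamma:=[\fh_\gamma,\fh_\gamma]$. Like every subalgebra of $\fk$, the algebra $\fh_\gamma$ is the orthogonal sum of its center and of its derived algebra, which is semisimple. Hence the map $\gamma\mapsto\fs_\gamma$ is locally constant outside of a set of at most $\ell$ \emph{jumps}.

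\begin{definition}\label{regular}
A number $\gamma$ is \emph{regular} if the interval $[\gamma-2,\gamma]$ contains no jump.
\end{definition}

Negative numbers are regular, and the non-regular numbers form a union of at most $\ell$ closed intervals of length $2$. The next lemma explains the number $2$.

\begin{lemma}\label{directions}
Given $\gamma\in\RR$ and $\eps>0$, there is a $\rho>0$ such that for almost all $d$ the following holds. If $e^X\in B_\gamma$ and $1/d\le|X|\le\rho$, then $\dist(X,\fh_{\gamma-2})\le\eps|X|$.
\end{lemma}

\begin{proof}
Otherwise there are, for almost all $d$, vectors $X=X_d$ with $e^X\in B_\gamma$, $|X|\ge1/d$, $\dist(X,\fh_{\gamma-2})>\eps|X|$ and $\lim|X|=0$. Let $U:=\lim X/|X|$. For $0\le u\le1$ the integer $m=\lfloor u/|X|\rfloor$ is at most $d$, so $e^{mX}\in B_{\gamma-2}$ by Lemma~\ref{zeta}(3). In the limit, $e^{uU}\in H_{\gamma-2}$. Thus $U\in\fh_{\gamma-2}$, a contradiction.
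\end{proof}

Conversely, every direction of $\fs_\gamma$ occurs in $B_\gamma$ at every scale. We prove this by a recursion on commutators, of the kind used in the theorem of \name{Solovay} and \name{Kitaev} \cite{DN}.

\begin{lemma}\label{allscales}
Let $\gamma$ be regular and $\eps>0$. There is a $\rho>0$ such that for almost all $d$ the following holds. For $1/d\le\sigma\le\rho$ and $X\in\fs_\gamma$ with $|X|\le\sigma$, there is a $Z\in\fk$ with $e^Z\in B_\gamma$ and $|Z-X|\le\eps\sigma$.
\end{lemma}

\begin{proof}
We may assume that $\fs:=\fs_\gamma$ is not zero. Let $E_1,\dots,E_m$ be an orthonormal basis of $\fs$. Since $\fs=[\fs,\fs]$, the map $\fs^m\to\fs$, $(U_i)\mapsto\sum[U_i,E_i]$, is surjective. We may take $\eps\le\frac12$ so small that this map still has a right inverse, of uniformly bounded norm, when the $E_i$ are replaced by any $E_i'\in\fs$ with $|E_i'-E_i|\le\eps$. The implied constants below depend only on $K$ and $\fs$.

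Since $\gamma$ is not a jump, there is a $\gamma'>\gamma$ with $\exp\fs\subseteq\lim B_{\gamma'}$. Let $0<\lambda\le\frac12$ be small compared with $\eps$, and such that $(4m)^2\le\lambda^{\gamma-\gamma'}$. By Lemma~\ref{zeta}(3), a product of at most $(4m)^j$ elements of $B_{\gamma'}$ lies in $B_\gamma$ as long as $\lambda^j\ge1/d$. Choose $\rho\le\lambda^2$ such that Lemma~\ref{directions} holds with $(\lambda,2\rho)$ in place of $(\eps,\rho)$. For almost all $d$, every point of $\exp\fs$ is within $\eps\lambda\rho/2$ of $B_{\gamma'}$.

We show by induction on $j$ that, for $\lambda^{j+1}\rho<\sigma\le\lambda^j\rho$ and $\sigma\ge1/d$, we can take for $e^Z$ a product of at most $(4m)^j$ elements of $B_{\gamma'}$. For $j=0$ take a point of $B_{\gamma'}$ closest to $e^X$.

Let $j\ge1$ and $\sigma':=\sigma/\lambda$. By induction there are $g_i=e^{\sigma'Z_i}\in B_\gamma$ with $|Z_i-E_i|\le\eps$, each a product of at most $(4m)^{j-1}$ elements of $B_{\gamma'}$. Since $1/d\le|\sigma'Z_i|\le2\rho$, the vector $Z_i$ is within $2\lambda$ of $\fh_{\gamma-2}$. By regularity, this algebra is the orthogonal sum of $\fs$ and of its own center. So the orthogonal projection $E_i'$ of $Z_i$ to $\fs$ satisfies
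\[
|E_i'-E_i|\le\eps,\qquad [U,Z_i]=[U,E_i']+O(\lambda|U|)\quad\text{for }U\in\fs .
\]
Choose $U_i\in\fs$ with $|U_i|=O(\lambda)$ and $\sigma'\sum[U_i,E_i']=X$, and choose $h_i\in B_{\gamma'}$ within $\lambda^2$ of $e^{U_i}$. The product $\prod_i h_ig_ih_i^{-1}g_i^{-1}$ has at most $(4m)^j$ factors from $B_{\gamma'}$. By the \name{Campbell--Hausdorff} formula its logarithm is
\[
Z=\sigma'\sum_i(\Ad h_i-1)Z_i+O(\sigma'^2)=X+O(\lambda^2\sigma'+\sigma'^2)=X+O(\lambda\sigma).
\]
By the choice of $\lambda$ the error is at most $\eps\sigma$.
\end{proof}

\subsection{Removing the roots}
For a subalgebra $\fh\subseteq\fk$ let $\rt(\fh):=\dim\fh-\rk\fh$ be the number of its roots, so that $\rt(\fh)=\rt([\fh,\fh])$. For regular $\gamma$ put
\[
\tau(\gamma):=\nu(\gamma)-\rt(\fs_\gamma).
\]
One should think of $d^{\tau(\gamma)}$ as the size of a maximal torus of $B_\gamma$.

\begin{proposition}\label{tau}
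On the set of regular numbers the function $\tau$ is non-increasing and non-negative. For $\gamma<0$ it is equal to $r$.
\end{proposition}

\begin{proof}
The last claim is clear. Let $\gamma_1<\gamma_2$ be regular, and choose regular numbers $\gamma_1<\gamma_1'<\gamma_2'<\gamma_2$ with $\fs_{\gamma_i'}=\fs_{\gamma_i}$. Put $\fs:=\fs_{\gamma_1}$ and $\fh:=\fh_{\gamma_2'-2}$. Then $[\fh,\fh]=\fs_{\gamma_2}\subseteq\fs$. So the derived algebra of $\fs\cap\fh$ is $\fs_{\gamma_2}$, and $\dim(\fs\cap\fh)\le\rk\fs+\rt(\fs_{\gamma_2})$. Hence a linear complement $\fm$ of $\fs\cap\fh$ in $\fs$ satisfies $\dim\fm\ge\rt(\fs_{\gamma_1})-\rt(\fs_{\gamma_2})$. It is thus enough to prove
\begin{equation}\label{count}
\nu(\gamma_1)\ge\nu(\gamma_2)+\dim\fm\qquad\text{and}\qquad\nu(\gamma_1)\ge\dim\fs .
\end{equation}

There is a $b>0$ with $\dist(X,\fh)\ge b|X|$ for $X\in\fm$. Let $A\ge2$ be a large constant, depending only on $K$ and $b$, and let $0<\lambda<1/A$. Choose $\rho\le\lambda$ such that Lemma~\ref{allscales} holds for $(\gamma_1',\lambda,\rho)$ and Lemma~\ref{directions} holds for $(\gamma_2',b/2,4\rho)$. Put $\sigma_j:=\lambda^j\rho$, and let $J$ be the largest integer with $\sigma_J\ge1/d$.

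For $0\le j<J$ choose, in the ball of radius $\sigma_j$ in $\fm$, a maximal set $\Xi_j$ of points with mutual distances $\ge A\sigma_{j+1}$. It has at least $(A\lambda)^{-\dim\fm}$ elements. For each $X\in\Xi_j$ choose $g_j(X)\in B_{\gamma_1'}$ with $|\log g_j(X)-X|\le\sigma_{j+1}$, and form the products
\[
x=g_0(X_0)\,g_1(X_1)\cdots g_{J-1}(X_{J-1}),\qquad X_j\in\Xi_j .
\]
Since $J=O(\log d)$, all the sets $xB_{\gamma_2}$ are contained in $B_{\gamma_1}$, for almost all $d$.

Let $x,x'$ come from two sequences which first differ at the index $j$. The factors of index $>j$ have total length $O(\sigma_{j+1})$, and both $\sigma_j^2$ and $1/d$ are at most $\sigma_{j+1}$. Hence every element within $1/d$ of $x^{-1}x'$ has the form $e^Z$ with
\[
Z=X_j'-X_j+O(\sigma_{j+1}),
\]
where the constant depends only on $K$. As $X_j'-X_j\in\fm$ has length at least $A\sigma_{j+1}$, for large $A$ this implies
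\[
1/d\le|Z|\le4\rho\quad\text{and}\quad\dist(Z,\fh)>\tfrac b2|Z| .
\]
By Lemma~\ref{directions} such an element does not lie in $B_{\gamma_2'}$, and this set contains $B_{\gamma_2}B_{\gamma_2}^{-1}$. Therefore the sets $xB_{\gamma_2}$ have mutual distances $\ge1/d$, and
\[
\NN(B_{\gamma_1})\ge(A\lambda)^{-J\dim\fm}\,\NN(B_{\gamma_2}).
\]
In the limit we get $\nu(\gamma_1)\ge\nu(\gamma_2)+\dim\fm\cdot\log(A\lambda)/\log\lambda$. Letting $\lambda\to0$ gives the first inequality in \eqref{count}. For the second, make the same construction with $\fs$ in place of $\fm$. The estimate $|Z|\ge1/d$ then shows that the products $x\in B_{\gamma_1}$ themselves have mutual distances $\ge1/d$.
\end{proof}

\begin{theorem}\label{upper}
We have $\omega(G)\le r+2\ell$.
\end{theorem}

\begin{proof}
Let $\kappa$ be as in \ref{limit}. The regular numbers in $(0,\kappa)$ form finitely many open intervals, of total length at least $\kappa-2\ell$. On each of them $\fs_\gamma$ is constant, so $\tau(\gamma)+\gamma$ is non-increasing there by Theorem~\ref{decay}. By Proposition~\ref{tau}, the function $\tau$ does not increase from one interval to the next, and its values lie in $[0,r]$. Hence the total length of the intervals is at most $r$, that is, $\kappa\le r+2\ell$.
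\end{proof}

\subsection{Chains of semisimple subalgebras}
It remains to bound $\ell$.

\begin{lemma}\label{length}
We have $\ell\le2r$.
\end{lemma}

\begin{proof}
For a complex simple Lie algebra $\fs$ put $\delta(\fs):=2$ in the types $A_k$ ($k\ge2$) and $D_k$ ($k\ge4$), $\delta(\fs):=0$ in type $F_4$, and $\delta(\fs):=1$ otherwise. Extend $\delta$ additively to semisimple algebras. We prove $\ell(\fs)\le2\rk\fs-\delta(\fs)$ by induction on $\dim\fs$.

Intersecting a chain with one summand and projecting it to the other shows that $\ell(\fs'\oplus\fs'')\le\ell(\fs')+\ell(\fs'')$. So let $\fs$ be simple, and let $\fm$ be maximal among its proper semisimple subalgebras. We need
\[
\delta(\fs)+1\le2(\rk\fs-\rk\fm)+\delta(\fm).
\]
If $\rk\fm<\rk\fs$, this could only fail for $\fs$ of type $A_{4j+1}$ or $D_{4j+1}$ and $\fm$ a sum of $j\ge1$ copies of $F_4$. But then $\fm$ would have a faithful representation of dimension at most $8j+2<26j$, which is impossible. If $\rk\fm=\rk\fs$, the possibilities were listed by \name{Borel} and \name{de Siebenthal} \cite{BS}. There is none in type $A$, and otherwise they are the following, where $D_2=2A_1$ and $D_3=A_3$:
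\begin{gather*}
B_k\supset D_i+B_{k-i}\ \ (2\le i\le k),\qquad C_k\supset C_i+C_{k-i}\ \ (0<i<k),\\
D_k\supset D_i+D_{k-i}\ \ (2\le i\le k-2),\qquad G_2\supset A_2,\ 2A_1,\\
F_4\supset B_4,\ A_1+C_3,\ 2A_2,\qquad E_6\supset A_1+A_5,\ 3A_2,\\
E_7\supset A_7,\ A_1+D_6,\ A_2+A_5,\qquad E_8\supset A_8,\ D_8,\ A_1+E_7,\ A_2+E_6,\ 2A_4 .
\end{gather*}
In each case $\delta(\fm)\ge\delta(\fs)+1$.
\end{proof}

\section{Lower bounds, covariants and forms}

\subsection{The lower bound}
The following example completes the proof of the Main Theorem. It transports a standard example for tori to $G$ by means of the moment map, as is done in \cite{DM}.

\begin{proposition}\label{lower}
There is a $c>0$ such that $\beta(G,d)\ge c\,d^r$ for large $d$.
\end{proposition}

\begin{proof}
Let $\chi_1,\dots,\chi_r$ be a basis of the character group of a maximal torus $T$, and put $\chi_0=\chi_{r+1}=0$. For an integer $b\ge1$ consider the weights $\mu_i:=\chi_{i+1}-b\chi_i$, $0\le i\le r$, of length $O(b)$. Every integral relation among them is a multiple of $\sum b^{r-i}\mu_i=0$.

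Let $V_i$ be the irreducible representation with extremal weight $\mu_i$, and let $v_i\in V_i$ have weight $\mu_i$ and $\|v_i\|^2=b^{r-i}$. The vector $v=\sum v_i$ in the orthogonal sum $V=\bigoplus V_i$ satisfies $\langle Xv,v\rangle=0$ for $X$ in the Lie algebra of $T$, by the relation, and for root vectors $X$, because distinct weight spaces are orthogonal. By the theorem of \name{Kempf} and \name{Ness} \cite{KN}, a vector with this property has a closed orbit. So some homogeneous generator of $\OO(V)^G$ of positive degree does not vanish at $v$. Its restriction to $\bigoplus\CC v_i$ is a nonzero $T$-invariant, and so it has degree at least $b^r$.
\end{proof}

\subsection{Covariants}
Let $U\subset G$ be a maximal unipotent subgroup. The algebra of covariants of $V$ can be identified with $\OO(V)^U$.

\begin{corollary}\label{cov}
For $V$ of size $\le d$, the algebra $\OO(V)^U$ is generated by homogeneous highest weight vectors whose degrees and weights are $O(d^{r+2\ell+\eps})$, with a constant depending only on $G$ and $\eps>0$.
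\end{corollary}

\begin{proof}
Let $\lambda_1,\dots,\lambda_k$ generate the monoid of dominant weights. Let $E$ be the sum of the corresponding irreducible representations, and $u_0\in E$ the sum of their highest weight vectors. Suppose that $f\in\OO(V)^U$ has weight $\sum m_i\lambda_i$. The Cartan product gives an equivariant polynomial map $\pi$ of multidegree $(m_i)$ from $E$ to the module generated by $f$, with $\pi(u_0)=f$. The function $(v,u)\mapsto\pi(u)(v)$ is then invariant. Thus evaluation at $u_0$ is a surjective homomorphism $\OO(V\oplus E)^G\to\OO(V)^U$. It does not raise degrees, and it maps an invariant of multidegree $(m_i)$ in $E$ to an element of weight $\sum m_i\lambda_i$. Now apply Theorem~\ref{upper} to $V\oplus E$.
\end{proof}

\subsection{Forms}
We finally return to the case $G=\SL_q$, $q\ge2$.

\begin{corollary}
For fixed $q$ and $\eps>0$, the invariants and the covariants of any system of forms of degree $\le d$ in $q$ variables are generated in degree $O(d^{5(q-1)+\eps})$. A single form of degree $d\ge3$ has an indecomposable invariant of degree at least $(d-1)^{q-1}$.
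\end{corollary}

\begin{proof}
Only the second claim needs a proof. We use the well-known restriction which the stabilizer of a form imposes on degrees, cf.~\cite{BI}. The form
\[
f=x_1^{d-1}x_2+\dots+x_{q-1}^{d-1}x_q+x_q^d
\]
is nonsingular, so its discriminant is not zero. Hence some indecomposable invariant, of degree $m>0$ say, does not vanish at $f$. Let $\xi$ be a root of unity of order $(d-1)^{q-1}$. The substitution $x_i\mapsto\xi^{(1-d)^{i-1}}x_i$ fixes $f$. Its determinant is $\xi^j$ with $j\equiv1\bmod(d-1)$, and so it has the same order as $\xi$. The invariant is multiplied by the $(md/q)$-th power of this determinant. Therefore $(d-1)^{q-1}$ divides $md$, and hence $m$.
\end{proof}

\begin{remark}
For small groups the bound $r+2\ell$ is better than $5r$. For binary forms it is $3$, in place of \name{Jordan}'s $6$. For ternary forms $\ell=2$ and it is $6$, where \name{Derksen}'s bound gives $18$ for a single form. The term $2\ell$ comes entirely from the non-regular intervals of Definition~\ref{regular}, on which our argument makes no use of the decay. We do not know how to remove it.
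\end{remark}

\end{document}
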